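\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{problem}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\eps}{\varepsilon}

\title{Sectionally dissipative homoclinic classes are $C^1$-generically hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider, in any dimension, the chain recurrence class of a hyperbolic periodic point along which the area of every tangent $2$-plane is contracted. We prove that an arbitrarily small $C^1$-perturbation makes the class hyperbolic. These classes cannot contain heterodimensional cycles, and the result settles for them the local form of the conjecture of Bonatti and D\'{\i}az. In particular they are never wild.
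\end{abstract}

\setcounter{section}{-1}
\section{Notations}

\subsection{Classes of periodic points}
Let $M$ be a closed Riemannian manifold of dimension $d\ge2$ and $P$ a hyperbolic periodic point of $f\in\mathrm{Diff}^1(M)$. The \emph{index} of $P$ is the dimension of $W^u(P)$. We write $P(g)$ for its continuation, $H(P,f)$ for its homoclinic class and $C(P,f)$ for its chain recurrence class. The set of indices of the hyperbolic periodic points of $H(P,f)$ is $\ind(H(P,f))$. The set $C(P(g),g)$ is upper semicontinuous in $g$, and generically it equals $H(P(g),g)$ \cite{BC1}. The class $H(P,f)$ is \emph{wild} if $H(P(g),g)$ has no dominated splitting for any $g$ near $f$.

An open set $U$ with $f(\overline U)\subset U$ is a \emph{trapping region}. A \emph{quasi-attractor} is a chain recurrence class with a basis of trapping neighborhoods. By Conley theory, each point is joined to some quasi-attractor by pseudo-orbits with arbitrarily small jumps.

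The singular values of a linear map are $\sigma_1\ge\sigma_2\ge\cdots$, and Lyapunov exponents are $\lambda_1\ge\lambda_2\ge\cdots$. A compact invariant set is \emph{sectionally dissipative} if $\sigma_1\sigma_2(Df^n)\le Ce^{-cn}$ on it for some $C,c>0$. Equivalently, $\lambda_1+\lambda_2<0$ for all its ergodic measures.

\subsection{Sequences of matrices}
Let $(A_j)$ be matrices acting on $\R^D$ with $\|A_j^{\pm1}\|\le K_0$. Put $A_{j,k}=A_{k-1}\cdots A_j$ and assume
\begin{equation}\label{area}
\sigma_1\sigma_2(A_{j,k})\le Ce^{-c(k-j)}.
\end{equation}
A non-zero solution of $v_{j+1}=A_jv_j$ is \emph{expanded}, with constants $C,\chi>0$, if $|v_k|\ge C^{-1}e^{\chi(k-j)}|v_j|$ for $j\le k$. By \eqref{area}, the action on the quotient by an expanded vector is a uniform contraction. This gives the following standard facts.
\begin{enumerate}
\item[(L1)] A vector whose angle with an expanded vector is small enough, in terms of the constants only, is expanded too, and the angle decays exponentially. An expanded vector $v_k$ is exponentially close in direction to the major axis of the image of the unit ball by $A_{j,k}$.
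\item[(L2)] A two-sided sequence with an expanded vector is \emph{hyperbolic}. It preserves splittings $\R e_j\oplus E^s_j$, with $|e_j|=1$ and angles bounded below, expands $e_j$ and contracts $E^s_j$. The line $\R e_j$ depends only on the past, and exponentially little on the remote past. The space $E^s_j$ depends only on the future.
\item[(L3)] Hyperbolicity passes to sequences whose long windows are all close to windows of a uniformly hyperbolic family. Changing each matrix by $\kappa$ moves $e_j$ by $O(\kappa)$, and changes $\|A_{j,k}\|$ by a factor at most $Ce^{O(\kappa)(k-j)}$.
\end{enumerate}

\subsection{Maps with kinks}
We use maps $G=F+\Psi$ on domains of $\R^D$, with $F$ smooth and $\Psi$ continuous and piecewise affine, with finitely many pieces. The points near which $\Psi$ is not affine are the \emph{kinks}. They form a set $\Sigma_0$. We always fix finitely many compact $(D-1)$-dimensional polytopes, called \emph{sheets}, whose relative interiors cover $\Sigma_0$. Their union is $\Sigma$.

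The finite set of limit values of $DG$ at $x$ is $\partial G(x)$. It is upper semicontinuous in $x$. An \emph{itinerary} of an orbit $(x_j)$ is a choice of matrices $A_j\in\partial G(x_j)$.

\section{Introduction}

Which periodic points does the absence of domination force into a homoclinic class? Shinohara \cite{Sh} proved that, generically in dimension three, a wild class with a volume-expanding saddle of index one contains a saddle of index two. He left the following question open.

\begin{problem}[\cite{Sh}]
Is there, in dimension three, a wild homoclinic class whose index set is robustly equal to $\{1\}$?
\end{problem}

Behind it stands the conjecture of Bonatti and D\'{\i}az \cite{BD,Bo}: every diffeomorphism is $C^1$-approximated by hyperbolic ones or by ones with a robust heterodimensional cycle. Bonatti, Crovisier, D\'{\i}az and Gourmelon \cite[Section 1.3]{BCDG} stated a local form of it. If no perturbation has a cycle associated to $P$, then some perturbation should make the class of $P$ hyperbolic.

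They also extended Shinohara's theorem to all dimensions, and identified the obstruction to this line of argument, which is sectional dissipativity. Near a sectionally dissipative class all saddles have index one, so there is no cycle to create. The conjecture then predicts that the class itself can be made hyperbolic, however many tangencies it has. We prove this.

\begin{theorem}\label{main}
Let $P$ be a hyperbolic periodic point of a $C^1$-diffeomorphism $f$ of a closed manifold of any dimension. If $C(P,f)$ is sectionally dissipative, then there is $g$ arbitrarily $C^1$-close to $f$ such that $C(P(g),g)$ is hyperbolic.
\end{theorem}

\begin{corollary}\label{gen}
For $C^1$-generic diffeomorphisms, every sectionally dissipative homoclinic class is a hyperbolic basic set. In particular it is not wild and is not accumulated by sinks.
\end{corollary}

This is false in the $C^2$-topology, by the theorems of Newhouse \cite{N} and of Palis and Viana \cite{PV} on sectionally dissipative tangencies. For wild classes we obtain the following statement, with no assumption on Jacobians.

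\begin{theorem}\label{wild}
Let $d\ge3$ and let $f$ be $C^1$-generic. If the homoclinic class of a saddle $P$ has no dominated splitting, then one of the following holds.
\begin{enumerate}
\item The class contains two consecutive indices and a robust heterodimensional cycle.
\item For $f$ or for $f^{-1}$, there is $\delta>0$ such that all periodic orbits of the class satisfy $\lambda_1+\lambda_2\le-\delta$, while some ergodic measure of the class satisfies $\lambda_1+\lambda_2\ge0$.
\end{enumerate}
\end{theorem}

The second case is impossible if the ergodic measures of a generic homoclinic class are approximated, together with their exponents, by periodic orbits of the same class. This is expected (see \cite[Conjecture 2]{Bo} and \cite[Section 1.2]{BCDG}), but we do not prove it. So we answer the Problem negatively for sectionally dissipative classes, and in general only up to that approximation property. We make no claim about aperiodic classes.

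Let us compare with earlier work. Pujals and Sambarino \cite{PS} proved that in a sectionally dissipative region one can approximate by hyperbolicity or by a homoclinic tangency. Moreira \cite{Mo} showed that the tangencies of a horseshoe on a surface can be removed by $C^1$-perturbation. Matheus, Moreira and Pujals \cite{MMP} used his ideas to obtain hyperbolicity for a family of toy models of the H\'enon map. Crovisier and Pujals \cite{CP} describe the critical set that obstructs domination on surfaces. Theorem \ref{main} treats a whole class, in which critical orbits may be recurrent, exponents may vanish, and the stable direction may have any dimension and no conformal or dominated structure.

From Moreira we borrow two ideas: to bound the number of overlaps by general position, and to open gaps slowly along orbits that do not return. We also replace folds by corners, as in the Lozi map. Our parameter exclusions follow the transversality method of fractal geometry \cite{Fa}.

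Section \ref{outline} reduces the theorems to two propositions. The first is proved in Section \ref{kinks}, and the second in Sections \ref{models}--\ref{removal}.

\section{Outline of the proof}\label{outline}

\subsection{A first reduction}
We need two known results.

\begin{lemma}[\cite{PS}, in the form stated in {\cite[Section 1.2]{BC2}}]\label{PS}
Let $f$ be a $C^2$ Kupka--Smale diffeomorphism. Let $K$ be a compact invariant set with a dominated splitting $E^s\oplus E^c$, where $E^s$ is uniformly contracted and $\dim E^c=1$. Then the chain recurrent part of the maximal invariant set of a small neighborhood of $K$ consists of finitely many hyperbolic sets and finitely many attracting periodic circles with irrational rotation number.
\end{lemma}

\begin{lemma}[\cite{Go}]\label{Gou}
If $H(P,f)$ is non-trivial and has no dominated splitting with the dimensions of the hyperbolic splitting of $P$, then an arbitrarily small $C^1$-perturbation creates a homoclinic tangency of $P$.
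\end{lemma}

\begin{proposition}\label{reduce}
Under the hypothesis of Theorem \ref{main}, there is $g$ arbitrarily close to $f$ such that either $C(P(g),g)$ is hyperbolic, or all the following hold.
\begin{enumerate}
\item $g$ is $C^\infty$ and Kupka--Smale, and $C(P(g),g)$ is sectionally dissipative.
\item $P(g)$ has index one, and $W^u(P(g))$ meets a trapping region whose closure does not contain $P(g)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The hypothesis is open. We may assume that $P$ is not a sink, so that it has index one, and that $C(P,f)=H(P,f)$. Suppose the class has a dominated splitting $E\oplus E^c$ with $\dim E^c=1$. Then $E$ is contracted, by sectional dissipativity, and Lemma \ref{PS} applies to a smooth Kupka--Smale approximation.

Otherwise we create a tangency by Lemma \ref{Gou} and use the classical construction of a sink (compare \cite{Po}). By the local perturbations of \cite[Section 4.2]{Sh}, the return map near $P$ may be taken to be $(x,y)\mapsto(\mu x,Ay)$, with $x\in\R$ and $|\mu|\|A\|<1$. The transition near the tangency point $q=(1,0)\in W^u(P)$ may be taken to be $(1+u,y)\mapsto(\ell(y),y_0+uv+By)$. Add $\mu^{-n}$ to its first coordinate, with $n$ large. The return map near $q$ becomes
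\[(u,y)\mapsto\big(\mu^n\ell(y),\,A^n(y_0+uv+By)\big).\]
For a fixed small $u_0$ and a fixed large $C$, it sends the box $\{|u|\le u_0,\ |y|\le C\|A\|^n\}$ into its interior. This box contains $q$, so we get item 2, which is an open condition.
\end{proof}

\subsection{Passing to Euclidean space}
From now on $f$ satisfies items 1 and 2 of Proposition \ref{reduce}, and $\Lambda=C(P,f)$. Embed $M$ in $\R^D$ with $D>2d+1$. The normal bundle and its pull-back by $f$ are stably isomorphic and have rank greater than $d$, so they are isomorphic. Hence $f$ extends to a smooth embedding $F$ of a closed tubular neighborhood into its interior, which contracts the fibers as strongly as we like. The set $\Lambda$ is sectionally dissipative for $F$. By normal hyperbolicity \cite{HPS}, a map $C^1$-close to $F$ has an invariant manifold near $M$, on which it induces a diffeomorphism $C^1$-close to $f$. So it suffices to perturb $F$.

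Fix $\alpha<1$ so close to $1$ that \eqref{area} implies
\begin{equation}\label{alpha}
\sigma_1\sigma_2^\alpha(A_{j,k})\le Ce^{-c(k-j)/2}.
\end{equation}
Fix a small compact neighborhood $W_0$ of $\Lambda$ and an arbitrarily small $\eps>0$. All maps $G$ below satisfy $\Lip(G-F)\le4\eps$ and are as $C^0$-close to $F$ as we wish. They have the following properties.
\begin{enumerate}
\item[(S1)] $G$ is a $K_0$-bi-Lipschitz embedding. Matrices $4\eps$-close to $DF$ along fine pseudo-orbits in $W_0$ satisfy \eqref{area}.
\item[(S2)] $P$ has a continuation. Its chain recurrence class $\Lambda(G)$ lies in $W_0$, is upper semicontinuous in $G$ for the $C^0$-topology, and is not a quasi-attractor.
\item[(S3)] Compact invariant subsets of $W_0$ have Hausdorff dimension less than $2$.
\end{enumerate}
The last claim of (S2) comes from item 2 of Proposition \ref{reduce}. Property (S3) is the argument of \cite{DO}. For a fixed large $n$, the image by $G^n$ of a ball of small radius $r$ is covered by $C\sigma_1/\sigma_2$ balls of radius $C\sigma_2r$, and \eqref{alpha} bounds the dimension by $1+\alpha$.

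\subsection{The two main steps}
The first step obtains hyperbolicity at the price of kinks.

\begin{proposition}\label{lozi}
There is $G_0=F_0+\Psi$, with $F_0$ smooth and arbitrarily $C^1$-close to $F$, $\Lip\Psi\le\eps$, and $\Psi$ arbitrarily $C^0$-small, such that:
\begin{enumerate}
\item the itineraries of the orbits in $\Lambda(G_0)$ are uniformly hyperbolic, and their unstable directions are transverse to the sheets;
\item no periodic orbit meets $\Sigma$, and each orbit meets $\Sigma$ at most $D$ times.
\end{enumerate}
\end{proposition}

The second step moves the class off the kinks.

\begin{proposition}\label{remove}
For such a map $G_0$ and any $\eta>0$, there is $G'$ arbitrarily $C^0$-close to $G_0$, with $\Lip(G'-G_0)\le\eta$ and $\Lambda(G')\cap\Sigma_0=\emptyset$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\eta$ small and smooth $G'$ by convolution at a very small scale. The resulting map $G''$ is $C^1$-close to $F$. By (S2), $\Lambda(G'')$ is close to $\Lambda(G_0)$ and stays away from $\Sigma_0$. On it $DG''$ is $2\eta$-close to $DG_0$, so it is hyperbolic by (L3). Restrict $G''$ to its invariant manifold near $M$.
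\end{proof}

\begin{proof}[Proof of Corollary \ref{gen}]
Cover the pairs $(f,P)$ by countably many open sets of diffeomorphisms, each with a continuation $P(g)$. In each of them, hyperbolicity and sectional dissipativity of $C(P(g),g)$ are open conditions. By Theorem \ref{main}, the second without the first holds on a nowhere dense set. Finally, generically $C(P,f)=H(P,f)$, and a hyperbolic chain recurrence class is locally maximal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}]
If the class has two indices, the first case holds by \cite{ABCDW,BD}. Assume that it has only one. Since $f$ is generic, it is not a limit of diffeomorphisms with a robust cycle associated to the continuation of $P$. By \cite[Theorem 1, the remark after it, and Corollary 2]{BCDG}, for $f$ or $f^{-1}$ the index is one and the saddles homoclinically related to $P$ satisfy $\lambda_1+\lambda_2\le-\delta$ for some $\delta>0$. Generically these are all the periodic points of the class. The class is not hyperbolic, so by Corollary \ref{gen} it is not sectionally dissipative.
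\end{proof}

\section{Creation of a hyperbolic map with kinks}\label{kinks}

\subsection{Strategy for the proof of Proposition \ref{lozi}}
A product of derivatives can be much smaller than the product of their norms, because an expanded vector may arrive in a direction that is contracted next. A small sawtooth perturbation, which we call a \emph{kick}, prevents this at the cost of a fixed factor. We first show that orbits can be cut into blocks whose norms pay for any fixed cost per cut. We then place a kick at each cut.

\subsection{Four lemmas}

\begin{lemma}\label{cuts}
For each $K>1$ there are $T_0$ and a neighborhood $W$ of $\Lambda$ with the following property. For each $x\in W$ there are times $0=t_0<\dots<t_m\le T_0$, $m\ge1$, such that
\[\prod_{i<m}\|DF^{t_{i+1}-t_i}(F^{t_i}x)\|>K^m.\]
\end{lemma}

\begin{proof}
By compactness it is enough to treat each $x\in\Lambda$, with $f$ in place of $F$. Every ergodic measure on $\Lambda$ has $\lambda_1\ge0$, for otherwise it would be carried by a sink \cite{Ka}.

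Let $p_n(x)$ be the maximum, over partitions of $[0,n)$ into $m$ blocks, of the sum of the logarithms of the block norms minus $m\log K$. This sequence is continuous and superadditive. Suppose $p_n(x)\le0$ for all $n$. A limit $\nu$ of empirical measures of $x$ satisfies $\int p_k\,d\nu\le0$ for all $k$. So some ergodic $\mu$ has $\lim p_n/n\le0$ almost everywhere. It follows that $\lambda_1(\mu)=0>\lambda_2(\mu)$. Let $E$ be the Oseledets line of $\lambda_1$.

We claim that $\|Df^n(y)\|\le K^3\|Df^n|_{E_y}\|$ for almost every $y$ and all $n$. If not, a typical orbit contains disjoint blocks, with positive frequency, on which this fails. Take these blocks and the intervals between them as a partition. Each such block gains $3\log K$ over the growth along $E$ and costs at most two cuts. So $\lim p_n/n>0$, a contradiction.

The claim gives $\|Df^{n+k}(y)\|\ge K^{-6}\|Df^n(y)\|\|Df^k(f^ny)\|$ on the support of $\mu$. All measures there have $\lambda_1\ge0$. The semi-uniform ergodic theorem \cite{SS} then gives $\|Df^n\|\ge e^{-cn/4}$ on this support for large $n$. By \eqref{area}, both $\sigma_2$ and $\sigma_2/\sigma_1$ decay exponentially. By the singular value criterion for domination \cite{BG}, the support has a splitting as in Lemma \ref{PS}. It is not hyperbolic, since $\lambda_1(\mu)=0$. It is not an attracting irrational circle, since such a circle is a whole chain recurrence class and cannot lie in $\Lambda$. This is a contradiction.
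\end{proof}

\begin{lemma}\label{sard}
Fix $\Psi$ and $\Sigma$. For a $C^\infty$-generic perturbation $F'$ of $F$, the map $F'+\Psi$ satisfies item 2 of Proposition \ref{lozi}.
\end{lemma}

\begin{proof}
For segments of length at most $T$ the condition is open. To get density, add a polynomial map of degree at most $T$. Its values at $T+1$ distinct points are independent parameters. Fix the branches of $\Psi$ and the sheets involved.

A periodic orbit through a sheet solves $D+1$ equations in the initial point and the parameters. These are independent: vary the initial point and the value at the last point. A segment of distinct points which meets $D+1$ sheets at different times also solves $D+1$ independent equations: vary the initial point for the first, and the value at the preceding point for each of the others. In both cases the solutions project to a null set of parameters.
\end{proof}

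In particular, if $\#\partial\Psi(x)\le M_0$ for all $x$, then each orbit has at most $M_0^D$ itineraries.

\begin{lemma}[Kicks]\label{kick}
There are $M_0,c_0>0$, depending only on $D$, with the following property. Let $Z$ be compact. For each $x\in Z$ let an open set $O_x\ni x$ be given, with at most $m$ triples $(a,v,\ell)$ made of a number, a unit vector and a unit covector. Put $\theta=c_0\eps/m^2$. Then there is an arbitrarily $C^0$-small piecewise affine $\Phi$, supported in $\bigcup O_x$, with $\Lip\Phi\le\eps/2$, such that:
\begin{enumerate}
\item for each $E\in\partial\Phi(y)$, either $E=0$ and $y\notin Z$, or there is $O_x\ni y$ with $|a+\ell(Ev)|\ge\theta$ for all its triples;
\item each sheet lies in some $O_x$, and its unit normal $\xi$ satisfies $|\xi(v)|\ge\theta$ for all the triples of $O_x$;
\item at each point there are at most $M_0$ values of $\partial\Phi$ and at most $M_0$ normals of sheets.
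\end{enumerate}
\end{lemma}

\begin{proof}
Cover $Z$ by cubes $Q$ of a fine grid, so that each doubled cube lies in some $O_x$. Treat the cubes one after another. To $Q$ we attach the term $wV$, where
\[V(y)=\max_k\Big(\varrho-\max_{0\le i\le D}\xi_i(y-c_k)\Big)_+ .\]
Here the covectors $\xi_i$ are near the vertices of a regular simplex centered at $0$, the number $\varrho$ is tiny, and the $c_k$ form a net of $Q$ so fine that $V>0$ on $Q$. The derivative of $wV$ is one of the $-w\otimes\xi_i$ where $V>0$. The normals to its kinks are the $\xi_i$ and the $\xi_i-\xi_j$.

In this proof $c$ denotes small constants depending on $D$. Choose $w$ with $|w|\le c\eps$ and $|\ell(w)|\ge c\eps/m$ for all $\ell$. On the doubled cube, the derivative $E'$ of the earlier terms takes a number of values bounded in terms of $D$. Choose the $\xi_i$ successively so that
\[|\xi_i(v)|,\ |(\xi_i-\xi_j)(v)|\ge c/m,\qquad |a+\ell(E'v)-\ell(w)\xi_i(v)|\ge\theta .\]
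This is possible, since each condition excludes a slab of width $O(c/m)$. On each piece of the sum $\Phi$, item 1 is ensured by the last term that is non-zero there.
\end{proof}

The next lemma is a version of Krieger's marker lemma \cite{Kr}.

\begin{lemma}[Markers]\label{marker}
Let $X\subset W_0$ be a compact $G$-invariant set with finitely many periodic points of each period. Let $T\ge1$, and let $N$ be a neighborhood of its periodic points of period less than $T$. There are a finite union $\Pi$ of hyperplanes, cutting a neighborhood of $X$ into arbitrarily small boxes, an integer $R$, and a rule for marking times on fine pseudo-orbits near $X$, such that:
\begin{enumerate}
\item each orbit in $X$ meets $\Pi$ at most once;
\item whether $t$ is marked depends only on the boxes of $x_j$ for $|j-t|\le R$;
\item marks are at least $T$ apart, and $x_t\in N$ if no mark is at distance less than $T$ from $t$.
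\end{enumerate}
For a point of $\Pi$, any adjacent box may be used.
\end{lemma}

\begin{proof}
Hyperplanes form a manifold of dimension $D$. Fix $j\ge1$. The pairs of hyperplanes passing through $x$ and $G^jx$ respectively, for some $x\in X$, form a set of dimension at most $\dim X+2D-2$. The hyperplanes through both $x$ and $G^jx\ne x$ form a set of dimension at most $\dim X+D-2$. By (S3) both sets are null. So is the set of hyperplanes through a periodic point. Thus a generic perturbation of a fine grid satisfies item 1.

List as $B_1,\dots,B_s$ the closed boxes which are disjoint from their first $T-1$ iterates. If the boxes are small, all the others lie in $N$. At stage $i$, mark the times spent in $B_i$ which are at distance at least $T$ from the marks of earlier stages. Take $R=sT$.
\end{proof}

\subsection{Kicks along regular orbits}

\begin{lemma}\label{columns}
There are a neighborhood $W$ of $\Lambda$, a set $\Pi$ as in Lemma \ref{marker} for $X=\Lambda$, and constants $R,C_1,\chi_1$ with the following property. For each $\rho>0$ there is $G_1=F_1+\Psi_1$, with $\Lip\Psi_1\le\eps/2$, with $F_1-F$ arbitrarily $C^1$-small and $\Psi_1$ arbitrarily $C^0$-small, satisfying the conclusion of Lemma \ref{sard} and item 3 of Lemma \ref{kick}, and such that the following holds.

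Let $(x_j)_{-R\le j\le n+R}$ be a sufficiently fine pseudo-orbit in $W$ at distance at least $\rho$ from $\Pi$. Then each itinerary has a vector which is $(C_1,\chi_1)$-expanded on $[0,n]$ and makes an angle at least $1/C_1$ with the sheets that it meets.
\end{lemma}

\begin{proof}
Let $\theta$ be given by Lemma \ref{kick} for $m=M_0^D$. Apply Lemma \ref{cuts} with $K=32K_0/\theta$. Let $n_1$ be a large integer, specified below. Every invariant measure on $\Lambda$ satisfies $\int\log\|DF^{n_1}\|\ge0$. So there is $T_1$ such that each orbit near $\Lambda$ starts, within $T_1$ steps, a block of length $n_1$ and norm greater than $1/2$.

Choose, in this order, $T>T_1+n_1$ large, a small neighborhood $N$ of the periodic points of $\Lambda$ of period less than $T$, and $T_2$ large. These periodic points are saddles of index one. Apply Lemma \ref{marker}, with boxes so small that the derivatives of the blocks used below are almost constant on each box.

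\emph{The schedule.} After each mark we select one block of length $n_1$ as above, and call it a \emph{short anchor}. If consecutive marks $t<t'$ satisfy $t'-t>T_2+2T$, we call $[t+T,t'-T)$ a \emph{long anchor}; infinite ends are allowed. During a long anchor the orbit stays in $N$ and follows one periodic orbit.

The interval between two consecutive anchors is a \emph{column}. Columns have bounded length. We cut each column, from the left, into successive intervals given by Lemma \ref{cuts}, each divided into its blocks, followed by a last block of length less than $T_0$. All these choices are made from the boxes visited. After enlarging $R$, the role of a time in this schedule is determined by the boxes visited within $R$ steps.

We kick at the first step of every block and of every anchor. For a block or a short anchor with derivative $B'\circ DF$, we take a unit covector $\ell$ with $|B'w|\ge\|B'\||\ell(w)|$ for all $w$. For a long anchor, we take $\ell$ vanishing on the stable space of the periodic orbit at the next step. At the start of each column we fix a vector $e$. It is the major axis of the image for the preceding short anchor, or the unstable direction of the periodic orbit after a long anchor.

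\emph{The kicks.} We construct them in layers, according to the time $j$ elapsed since the start of the column. Let $Z_j$ be the compact set of points where a kick is scheduled at time $j$ and whose $F$-orbit stays $\rho/2$-away from $\Pi$ for $R$ steps in both directions. The schedule is locally constant near these sets. So they are pairwise disjoint, and layers supported near them act only at their scheduled times.

Suppose the layers before $j$ are built, and apply Lemma \ref{sard}. At $x\in Z_j$ the vector $e$ has at most $M_0^D$ normalized images $v$, one for each itinerary. Apply Lemma \ref{kick} to the triples $(\ell(DF\,v),v,\ell)$. Take $O_x$ so small that the images of $e$ arriving in $O_x$ are within $\theta/(100K_0)$ of the listed ones. All later perturbations are chosen small enough to preserve these finitely many open conditions.

\emph{Growth.} A block with derivative $B$ multiplies the tracked vector by at least $\theta\|B\|/(16K_0)$. So each interval from Lemma \ref{cuts} at least doubles it. Hence $e$ is expanded in the column, with constants depending only on $T_0$ and $\theta$. By (L1) there is $\delta_1>0$, independent of $n_1$ and $T$, such that a vector starting within angle $\delta_1$ of $e$ stays within $\theta/(100K_0)$ of the tracked one. All the kicks of the column, and that of the next anchor, therefore work for it too.

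For a short anchor, $\sigma_2/\sigma_1\le Ce^{-cn_1}$. For large $n_1$, the kicked vector thus leaves the anchor within angle $\delta_1$ of the next vector $e$, and it loses only a bounded factor. For large $T$, the gain between consecutive marks exceeds these losses. For small $N$ and large $T_2$, a long anchor expands the kicked vector and brings it within $\delta_1$ of the next $e$. So the construction propagates and gives an expanded vector, with constants independent of $\rho$. Transversality is item 2 of Lemma \ref{kick}.
\end{proof}

\subsection{Proof of Proposition \ref{lozi}}
It remains to repair the passages near $\Pi$. Choose $n_2$ large in terms of $R,C_1,\chi_1$, and then $T_3$ much larger. Take $\rho$ and $W$ so small that visits to the $3\rho$-neighborhood of $\Pi$ are at least $T_3$ apart. Let $G_1$ be given by Lemma \ref{columns}.

Let $Z$ be the set of points $x_0$ of $W$ such that $x_{R+1}=G_1^{R+1}x_0$ is $2\rho$-close to $\Pi$; only points whose orbit stays near $\Lambda$ for $T_3$ steps in both directions matter. For $x_0\in Z$, consider all itineraries on $[-n_2,n_3]$, where $n_3=2R+2+n_2$. For each of them, let $v$ be the major axis of the image of $A_{-n_2,0}$. Consider the following covectors $\ell$, normalized: one with $|A_{1,n_3}w|\ge\|A_{1,n_3}\||\ell(w)|$, and the pull-backs to time $1$ of the normals of the sheets met during $[1,n_3]$.

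By Lemma \ref{sard}, the number of triples $(\ell(A_0v),v,\ell)$ is bounded in terms of $D$. Apply Lemma \ref{kick}, with small sets $O_x$, and call its constant $\theta'$. Add the resulting $\Phi$ to $G_1$.

Follow an expanded vector along an orbit in $W$ which arrives at such a kick. By (L1), it is within $Ce^{-cn_2}\ll\theta'$ of the direction $v$. After the kick, each covector $\ell$ takes a value at least $\theta'/2$ on it in modulus. So the vector is transverse to the sheets met during $[0,n_3]$, and it is multiplied by at least $c\theta'\|A_{1,n_3}\|$.

From time $2R+2$ on, Lemma \ref{columns} provides another expanded vector. Both vectors lose at most a factor depending on $R,C_1,\theta'$ during $[1,n_3]$. By \eqref{area}, their angle at time $n_3$ is at most $C(R,C_1,\theta')e^{-cn_2}$. By (L1), our vector is then expanded, and transverse to the sheets, until the next kick of $\Phi$. The loss at each passage is bounded independently of $T_3$, and the gain between passages exceeds it.

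Thus every itinerary of a complete orbit in $W$ has an expanded vector uniformly transverse to the sheets. Item 1 follows from (L2) and (S2). It is an open condition, and a last application of Lemma \ref{sard} gives item 2. \qed

\section{Piecewise affine models and holes}\label{models}

\subsection{Strategy for the proof of Proposition \ref{remove}}
We first make the map piecewise affine and generic. Then we establish three properties. Orbits that start on $\Sigma$ return near the singularities only slowly (Lemma \ref{slow}). Each short unstable segment contains a hole, that is, a fairly large part which escapes (Lemma \ref{holes}). The points of $\Sigma$ whose past stays near the class form a porous set (Proposition \ref{porous}). In Section \ref{removal} we use the time given by the first property to push this porous set into the holes.

We now write $G_0=F+\Psi$. Let $W$ be a thin compact neighborhood of $\Lambda(G_0)$. A sequence $(x_j,A_j)$ is \emph{admissible} if $(x_j)$ is a $\rho_0$-pseudo-orbit in $W$, and $A_j$ is $\eta$-close to a value of $\partial G_0$ at a point $\rho_0$-close to $x_j$. Decrease $\eta$, $\rho_0$ and $W$ so that the following holds.
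\begin{enumerate}
\item[(H)] Admissible sequences extend to two-sided ones and are uniformly hyperbolic, with a rate $\chi>0$ in both directions. Their unstable directions are uniformly transverse to the nearby sheets. Moreover, $W$ is covered by finitely many open sets $U_i$, each with a rotated copy $\mathcal G_i$ of the standard periodic triangulation of $\R^D$, such that unstable directions in $U_i$ are uniformly transverse to all faces of $\mathcal G_i$.
\end{enumerate}
The $\mathcal G_i$ exist because, by item 2 of Proposition \ref{lozi}, each point of $\Lambda(G_0)$ has only finitely many unstable directions.

From now on $C,c$ and the constants in $O(\cdot)$ depend only on $G_0$ and (H). Constants $C',c'$ may depend on later choices. We fix a small $\kappa>0$, specified in Section \ref{removal} in terms of $G_0$ and (H) only.

A \emph{grid function} is supported in some $U_i$ and is affine on the simplices of a scaled and translated copy of $\mathcal G_i$. It has a prescribed finite set of \emph{free} vertices, and vanishes at the other vertices. A \emph{model} is a map $G$, $C^0$-close to $G_0$ with $\Lip(G-G_0)\le\kappa/3$, which near $W$ is the sum of $\Psi$ and of grid functions. Its \emph{walls} are the sheets and the faces of the simplices that have a free vertex. Its \emph{cells} are obtained by intersecting the closure of a component of the complement of $\Sigma$ with, for each grid, either such a simplex or the closure of the complement of their union.

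The map $G$ is affine on each cell. A \emph{word} is a sequence of cells. We say that $G$ has \emph{small multiplicity} if each orbit segment of length $n$ has at most $C'e^{O(\kappa)n}$ words. By compactness and submultiplicativity, this persists under small changes of the values at the vertices.

\subsection{Generic models}

\begin{lemma}\label{mult}
There are models arbitrarily close to $G_0$, of arbitrarily small mesh, which have small multiplicity on $W$.
\end{lemma}

\begin{proof}
Take smooth functions $\psi_i$, supported in $U_i$, with sum $1$ near $W$. Interpolate $\psi_iF$ on a copy of $\mathcal G_i$ of mesh $h$, and let all the vertices in a fixed neighborhood of the support of $\psi_i$ be free. The error is $O(h)$ in the Lipschitz norm and $O(h^2)$ in the $C^0$-norm. The number of cells at a point is at most some $M_1$ independent of $h$. Choose $T$ with $M_1^{(D+2)/T}<e^\kappa$. It suffices to show that orbits meet the walls with frequency at most $(D+2)/T$.

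Perturb the vertex values by at most $h^2$. Consider a segment of length $T$ whose points are at mutual distances at least $Ch$. The map can be translated independently on the cells of its points. As in Lemma \ref{sard}, for generic values it meets the walls at most $D$ times.

The periodic points of $G_0$ near $W$ of period at most $T$ form a finite hyperbolic set $Y$ disjoint from $\Sigma$. Any other segment of length $T$ lies within $C_Th$ of $Y$. Translate the grids so that their faces are at distance greater than $c_Th$ from $Y$. Then only the segments that visit the annulus $\{c_Th\le\dist(\cdot,Y)\le C_Th\}$ remain to be considered. By hyperbolicity of $Y$, each passage through a fixed neighborhood of $Y$ spends a bounded time in this annulus. If it reaches the annulus, the passage lasts at least $c'\log(1/h)$ steps. So these segments have frequency tending to $0$ with $h$.
\end{proof}

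We call the grids of this lemma the \emph{first grids}. Consider a family of models $G_t$ with the same cells, obtained by varying vertex values in a small ball. Assume that the multiplicity is small on a compact set $W'\subset W$. A \emph{branch orbit} is a sequence of points $x_j\in W'$ and cells $X_j$ such that $\dist(x_j,X_j)\le\rho$ and $x_{j+1}$ is the image of $x_j$ by the affine extension of $G_t|_{X_j}$. The number $\rho$ and the ball of parameters are always taken very small, after the cells are fixed. A \emph{past} is a branch orbit indexed by $j\le0$.

\begin{lemma}\label{count}
Branch orbits, for all parameters together, have at most $C'e^{Cn}$ words of length $n$. For each $\sigma\in(0,1)$ there is a set of at most $C'\sigma^{-\alpha}$ words such that each past ends with one of them, and the matrix of that word maps the unit ball into the $C'\sigma$-neighborhood of $\R e_0$. The lengths of these words tend to infinity as $\sigma\to0$.
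\end{lemma}

\begin{proof}
Fix a large $n_0$ and cover $W'$ by very small cubes. Branch orbits starting in a given cube have at most $e^{O(\kappa)n_0}$ words of length $n_0$. For such a word, with matrix $A$, they end in one of $C\sigma_1(A)$ cubes. Give the word the weight $C\sigma_2(A)$, which bounds its action on the quotient by the unstable line. Multiply weights along concatenations.

By \eqref{alpha}, the sum of the $\alpha$-th powers of the weights of all words made of $k$ blocks is at most $C'2^{-k}$. Each block has weight between $K_0^{-n_0}$ and $1/2$. This gives the first claim. For the second, stop each past when its weight first falls below $\sigma$.
\end{proof}

The following identity is the basis of both parameter exclusions. Suppose $G_{t'}-G_t=s\varphi v$, where $\varphi$ is a scalar grid function and $v$ a vector. The difference $\Delta_j=x_j'-x_j$ of two branch orbits with the same word satisfies
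\begin{equation}\label{diff}
\Delta_{j+1}=A_j\Delta_j+s\,\varphi_{X_j}(x_j')\,v ,
\end{equation}
where $\varphi_{X_j}$ is the affine extension of $\varphi|_{X_j}$. By the \emph{bump} of a cell we mean the sum of the hat functions at the vertices of a simplex containing it, all of these vertices being free. It equals $1$ on the cell, and $|\varphi_{X_j}(x_j')|\le2$.

\begin{lemma}\label{slow}
Let the mesh of the first grids be small. For almost every choice of their vertex values there is $c'>0$ with the following property. For each branch orbit $(x_j)_{j\le n}$ with $x_0\in\Sigma$ and $n\ge1$, the distance from $x_n$ to the walls is at least $c'e^{-C_2n}$. Here $C_2$ depends only on $G_0$ and (H). Moreover, if a past ends on $\Sigma$, then all the walls through its endpoint lie in one hyperplane.
\end{lemma}

\begin{proof}
Let $R_0$ be a large constant. No periodic orbit of $G_0$ meets $\Sigma$. So, for a small mesh, the bump $\varphi$ of $X_0$ in a first grid vanishes on $X_j$ for $0<|j|\le R_0$.

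Fix a small $\delta$, a word for the past from Lemma \ref{count} with $\sigma=\delta$, a word for $[0,n)$, a sheet with normal $\xi$, and a wall with normal $\xi'$. Consider the parameters for which some branch orbit with these words has $x_0$ on the sheet and $x_n$ within $\delta$ of the wall. Let $v$ be close to the unstable vector at time $1$; the words determine it up to a small error. Compare two such parameters which differ by $s\varphi v$.

By \eqref{diff}, $\Delta_0$ is within $C'\delta+Ce^{-\chi R_0}|s|$ of $\R e_0$. Since $\xi(\Delta_0)=0$, transversality gives the same bound for $|\Delta_0|$. The term of \eqref{diff} at time $0$ contributes at least $c|s|\|A_{1,n}\|$ to $|\xi'(\Delta_n)|$. The terms at later times, together with $\Delta_0$, contribute at most $(C'\delta+Ce^{-\chi R_0}|s|)\|A_{1,n}\|$. As $|\xi'(\Delta_n)|\le2\delta$, we get $|s|\le C'\delta$.

By Fubini's theorem, these parameters have measure at most $C'\delta$. Summing over the words gives $C'e^{Cn}\delta^{1-\alpha}$. Take $\delta=e^{-C_2n}$ with $C_2$ large and apply the Borel--Cantelli lemma. For each of the remaining values of $n$, let $\delta\to0$ and use compactness.

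For the last claim, let $x_0$ lie in the intersection $L$ of two distinct hyperplanes, one of which carries a sheet. Use the bump of $X_{-1}$, and a unit vector $v$ orthogonal to $L$ and to $e_0$. Projecting \eqref{diff} on $v$ gives again $|s|\le C'\delta$.
\end{proof}

\subsection{Escape of unstable curves}
An \emph{unstable curve} is a Lipschitz arc of length at most $r_0$ whose tangent vectors are unstable directions of admissible pasts, all termwise $\kappa$-close to a single one. It is $O(\kappa)$-close in direction to a segment, and it crosses each sheet at most once. For small $r_0$, the derivative of a model varies by at most $\kappa$ on connected sets of diameter $r_0$ that avoid $\Sigma_0$. So a short unstable curve which does not cross $\Sigma$ is mapped to an unstable curve.

Let $G_2$ be a model given by Lemmas \ref{mult} and \ref{slow}. Each orbit in $\Lambda(G_2)$ meets $\Sigma$ at most once, and in a single hyperplane. Let $R$ be large in terms of $\kappa$; in particular $e^{\kappa R}>2$. Put
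\[V_s=\{x:\dist(x,\Lambda(G_2))\le sr\}.\]
For small $r$, orbits through $V_3$ visit a certain neighborhood of $\Sigma$ at most once in $R$ steps. Hence there is $r_1\ll r$ such that
\begin{equation}\label{once}
\begin{gathered}
\text{an unstable curve of length at most $r_1$ which meets $V_2$}\\
\text{is cut by $\Sigma$ at most once in $R$ steps.}
\end{gathered}
\end{equation}
This persists for nearby models. Keeping the longer piece every $R$ steps, we see that every unstable curve grows until one of its pieces has length $r_1$ or leaves $V_2$.

\begin{lemma}\label{noattr}
For small $r$, the set $V_3$ contains no quasi-attractor of $G_2$.
\end{lemma}

\begin{proof}
By (S2), it suffices to bound the number of quasi-attractors in the interior of $V_1$, for one value of $r$. Take any finite family of them, with trapping neighborhoods in $V_1$ that have disjoint closures. Each neighborhood contains an unstable curve of length $r_1$, obtained by growing a tiny segment.

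By \eqref{once}, the middle third of such a curve contains a subarc which stays at a uniform distance from $\Sigma$ for $R$ steps and whose image has length $r_1$. Repeating this, we find a point in the middle third whose forward orbit stays at a uniform distance from $\Sigma$. By the Lipschitz stable manifold theorem, this point has a local stable manifold of uniform size. By (H), that manifold meets every unstable curve which is close enough to the first one in the Hausdorff distance. So the curves in different trapping neighborhoods are uniformly separated, and their number is bounded.
\end{proof}

Fix such an $r$. Every point of $V_2$ can now leave $V_2$ along arbitrarily fine pseudo-orbits. To turn these into orbits we push the tips of the folds outward, an idea close to shadowing for tent maps \cite{CKY}.

\begin{lemma}\label{escape}
There are $T_e$ and a model $G_3$, arbitrarily close to $G_2$ and with small multiplicity, with the following property. For $G_3$ and all nearby models, each unstable curve of length $r_1$ which meets $V_2$ has a point that leaves $V_{7/4}$ within $T_e$ steps.
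\end{lemma}

\begin{proof}
Near a point of $\Sigma\cap V_3$ there is a single hyperplane of $\Sigma$. The derivative is $\kappa$-close to matrices $A_-$ and $A_+$ on its two sides. The preceding $R$ steps avoid $\Sigma$, so the unstable direction $e$ is almost constant there. Orient $e$ from the side $-$ to the side $+$.

Glue the vectors $A_-e$ by a partition of unity, and approximate the result by a sum $b$ of grid functions. Arrange that $b$ is supported in the interior of a small closed neighborhood $O$ of $\Sigma\cap V_3$, to which orbits do not return in $R$ steps. The new walls are then met at most once in $R$ steps, so the multiplicity stays small.

Let $\ell$ be a unit covector vanishing on an admissible stable space at the next step. By (H), $|\ell(A_\pm e)|\ge c$. We say there is a \emph{fold} if these two values have opposite signs. In that case $\ell(b)$ has the sign of $\ell(A_-e)$ near $\Sigma$, and $|\ell(b)|\ge c$. Exchanging the names of the sides replaces $A_-e$ by $-A_+e$, so the gluing respects this sign. Put $G_3=G_2+ab$ with $a>0$ tiny.

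Let $(y_j)$ be a pseudo-orbit of $G_2$ with jumps much smaller than $a$, which stays in $V_2$ until it leaves. Around $y_j$, use coordinates $(u,w)\in\R e_j\oplus E^s_j$, with adapted norms. Let $L$ be a large constant; we assume $\kappa\ll L^{-2}$. Say that an arc \emph{crosses} at time $j$ if it lies in $\{|u|\le La,\ |w|\le a/L\}$ and joins the two ends $u=\pm La$.

If $y_j\notin O$, the image of a crossing arc contains a crossing arc. Let $y_j\in O$. On a crossing arc, the next coordinate $u'$ equals $\phi(u)+a\ell(b)+O(a/L)$, with $\ell$ suitably normalized. Here $\phi(0)=0$, and $\phi$ is piecewise affine with at most two pieces, whose slopes have modulus at least $c$.

If $\phi$ is monotone, the values of $u'$ cover $[-ca,ca]$. Otherwise there is a fold, and we may assume that $\phi$ increases and then decreases. Then $u'\ge ca$ at $u=0$, while $u'\le-cLa+Ca$ at one of the two ends. Again the values of $u'$ cover $[-ca,ca]$. In both cases $|w'|\le CLa$. The following $R-1$ steps avoid $O$. They expand $u$ and contract $w$, with errors $O(\kappa La)$, and restore a crossing arc.

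So each arc crossing at time $0$ has a point whose $G_3$-orbit stays within $CLa$ of the pseudo-orbit. Given an unstable curve, iterate it $R$ times and keep an uncut piece, whose direction is now determined by its actual past. Unless it has already left $V_{7/4}$, this piece contains a crossing arc. By compactness, the pseudo-orbits leaving $V_2$ can be taken of bounded length. The conclusion is open under $C^0$-perturbation.
\end{proof}

We also require that $G_3$ satisfy Lemma \ref{slow}.

\begin{lemma}[Holes]\label{holes}
Let $G$ be a model close to $G_3$. For small $\delta$, each unstable segment $I\subset V_1$ of length $\delta$ contains a point $o$ with the following property. There is $n\le C\log(1/\delta)$ such that $G^no\notin V_{3/2}$, the earlier iterates lie in $W$, and, with $D_j=\|DG^j(o)\|$,
\[\dist(G^jo,\Sigma_0)\ge\delta^{1+O(\kappa)}D_j\quad(j<n),\qquad \delta D_j\le\delta^{-O(\kappa)}\quad(j\le n).\]
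\end{lemma}

\begin{proof}
Every $R$ steps, use \eqref{once} to keep an uncut piece whose preimage in $I$ has at least half the length of the previous one. By (H), after at most $C\log(1/\delta)$ steps the piece leaves $V_2$ or reaches length $r_1$. In the latter case, Lemma \ref{escape} gives a subarc of definite length which leaves $V_{3/2}$ within $T_e$ steps. Shortening it by a bounded factor, we may assume that it is not cut during these steps.

We obtain a segment $J\subset I$ of length at least $\delta^{1+O(\kappa)}$, whose iterates up to time $n$ are uncut unstable curves. Let $o$ be its midpoint. By (L3), the expansion along $J$ at time $j$ equals $D_j$ up to a factor $\delta^{\pm O(\kappa)}$. The upper bound on $D_j$ follows. So does the lower bound on the distance, since the curves are transverse to the sheets and do not cross them. If $G^j$ is not differentiable at $o$, any itinerary may be used to define $D_j$.
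\end{proof}

\section{Porosity along the sheets}\label{por}

\subsection{Statement and strategy}

\begin{proposition}\label{porous}
There are a model $G$ arbitrarily close to $G_3$ and a compact neighborhood $W'\subset V_{1/2}$ of $\Lambda(G)$, on which Lemma \ref{slow} holds, with the following property. Let $S$ be the compact set of endpoints of pasts in $W'$ that end on $\Sigma$. Let $0<\gamma<1$ and let $\delta$ be small. For each affine function $u$ with $\|du\|\le1$ and each interval $J$ of length $\delta$, the set $u(S)\cap J$ is covered by $\delta^{-\alpha\gamma-O(\kappa)}$ intervals of length $\delta^{1+\gamma}$.
\end{proposition}

Lemma \ref{count} bounds the dimension of $S$ by $\alpha$. This is not enough, because many different pasts could accumulate in one interval $J$. Such pasts lie near a common affine subspace of codimension two, and so do their preimages, since the map is piecewise affine. We add parameters which make this happen for only a few pasts at a time. They are placed in a rarely visited set, so that the new walls create few new words.

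\subsection{The new parameters}
Each word carries at most one periodic orbit, by (H). So $\Lambda(G_3)$ has finitely many periodic points of each period. They lie off $\Sigma$, by Lemma \ref{slow}, and they are hyperbolic. Apply Lemma \ref{marker} to $\Lambda(G_3)$, with a large height $T=q$ and a small neighborhood $N$. Denote its window by $R'$.

Take $\rho_1$ small. Let $B$ be the union of the $2\rho_1$-neighborhood of $\Pi$ and the set of marked points whose orbit stays farther than $\rho_1/2$ from $\Pi$ for $R'$ steps in both directions. Define a compact \emph{core} $B_0\subset B$ in the same way, with both distances replaced by $\rho_1$. Enlarge it slightly so that its boundary contains no periodic point. For fine pseudo-orbits in a small neighborhood $W'$ of $\Lambda(G_3)$ we have:
\begin{enumerate}
\item[(B1)] $B$ is visited at most twice in $q$ consecutive steps, and $\overline B$ contains no periodic point of period less than $q$.
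\item[(B2)] There is $T''$ such that, if $B_0$ is not visited within $T''$ steps of time $0$, then $x_0\notin B$ and $x_0$ is very close to a periodic point of period less than $q$.
\end{enumerate}
Indeed, an orbit which avoids $B_0$ stays $\rho_1$-away from $\Pi$, hence has no marks, hence stays in $N$. In (B2) we take the closeness such that a stay of length $n$ near these periodic orbits has at most $C'e^{O(\kappa)n}$ words for $G_3$.

Fix $T'\gg T''+q$. Then add grids of a very small mesh $h_2$, whose free vertices cover a neighborhood of $B_0$ inside $B$. Their cells are called \emph{fine}, and the cells of $G_3$ \emph{coarse}. By (B1) the multiplicity remains small on $W'$. We now vary the vertex values of both the first and the fine grids. By Fubini's theorem, Lemma \ref{slow} and the next lemma hold together for almost every parameter. We let $G$ be such a model.

\begin{lemma}\label{places}
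For almost every parameter there is $\tau\in(0,h_2)$ with the following property. Let $L$ be an affine subspace of codimension two and let $1\le j\le T'+T''$. Consider the pasts such that $\dist(x_0,L)\le\tau$, the vector $e_0$ makes an angle at least $c$ with $L$, and $x_{-j}$ is the first point of $B_0$ among $x_{-1},x_{-2},\dots$. Then their points $x_{-j}$ are covered by $Cj$ balls of radius $Ch_2$.
\end{lemma}

\begin{proof}
Fix $k>2D/(1-\alpha)$, and a large constant $R_1<q$. Suppose there are more than $k(2j+2R_1+1)$ such pasts whose points $x_{-j}$ are $Ch_2$-separated. Draw an arrow from a past $x$ to a past $x'$ if $x_{-i}$ is within $Ch_2/3$ of $x'_{-j}$ for some $i\ne j$ with $0<i\le j+R_1$. At most $j+R_1$ arrows leave each past.

For small $h_2$ there is no loop. In the limit, a loop with $i<j$ would give a periodic point on $\partial B_0$, and a loop with $i>j$ would contradict (B1). So we can select $k$ pasts with no arrows between them. Let $\varphi_1,\dots,\varphi_k$ be the fine bumps of their cells at time $-j$. Down to time $-j-R_1$, each $\varphi_i$ vanishes on all the other cells of the $k$ words.

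We estimate the measure of the parameters for which such a $k$-tuple exists. Replace $L$ by an element of a $\tau$-net of subspaces, which has at most $C'\tau^{-2D}$ elements. Fix $k$ words from Lemma \ref{count} with $\sigma=\tau$, and fix the remaining parameters.

For the $i$-th word, take a unit covector vanishing on the direction of $L$ and on $e_0$. Let $\zeta_i$ be its pull-back to time $-j+1$. It vanishes on the unstable line, and $|\zeta_i|\ge K_0^{-j}$. For small $\tau$ its direction is almost the same for all parameters and all pasts with this word. So we may fix a unit vector $v_i$ with $\zeta_i(v_i)\ge|\zeta_i|/2$.

Compare two parameters with these data which differ by $\sum s_i\varphi_iv_i$. Apply the covector to $\Delta_0$ for the $i$-th past. The result is $O(\tau)$, since both endpoints are near $L$. By \eqref{diff} it is the sum of three terms: $s_i\zeta_i(v_i)$, a contribution at most $Ce^{-\chi R_1}|\zeta_i|\max_l|s_l|$ from the times before $-j-R_1$, and a contribution at most $C'\tau$ from the start of the word. Hence $\max_l|s_l|\le C'\tau$.

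By Fubini's theorem these parameters have measure at most $C'\tau^k$. The total measure is at most $C'\tau^{k(1-\alpha)-2D}$, which tends to $0$ with $\tau$.
\end{proof}

\subsection{Proof of Proposition \ref{porous}}
It suffices to treat one sheet, in a hyperplane $\mathcal H$ with normal $\xi$. Call a past \emph{alive} if $x_0$ lies on this sheet and $u(x_0)\in J$. For a word $\omega$ on $[-n,0)$, let $G_\omega$ be the composed affine map and $A_\omega$ its matrix. Let $w(\omega)$ be the norm of $du\circ A_\omega$ on $\ker(\xi\circ A_\omega)$.

By (H), $w(\omega)\le Ce^{-\chi n}$, and $e_{-n}$ is uniformly transverse to $\ker(\xi\circ A_\omega)$. Fix $u_0\in J$. If $w(\omega)>0$, each alive past with word $\omega$ has $x_{-n}$ within $\delta/w(\omega)$ of the subspace
\[L_\omega=\{x:\ G_\omega x\in\mathcal H,\ u(G_\omega x)=u_0\}.\]

Cut each alive past into \emph{legs}, going backward. If $B_0$ is visited within the next $T'+T''$ steps, the leg ends at the first such visit; we call it a \emph{core leg}. Otherwise it is a \emph{waiting leg}, of length $T'$. Stop as soon as the word $\omega$ read so far satisfies $\delta/w(\omega)>\tau$. This happens after at most $C\log(1/\delta)$ steps. We count the possible words for the next leg, given the previous legs.

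\emph{Core legs of length $j$.} Apply Lemma \ref{places} to $L_\omega$. The far endpoint lies in one of $Cj$ balls of radius $Ch_2$. Since $h_2$ is small in terms of $T'$, each ball allows at most $C_3e^{O(\kappa)j}$ coarse words, where $C_3$ depends only on $G_3$.

Two legs with the same ball and the same coarse word are $Ch_2$-close at the far end. At the near end both are within $\tau$ of $L_\omega$, which is transverse to the unstable direction. By hyperbolicity they are $Ch_2$-close at all times. So each visit to $B$ allows at most $C$ fine cells. By (B1), there are at most $CC_3\,j\,e^{O(\kappa)j}$ words in all.

\emph{Waiting legs.} By (B2), such a leg stays near a short periodic orbit, outside $B$, except during its first $T''$ steps. If it follows a waiting leg, there is no such exception. If it follows a core leg, it starts in a known fine cell. The number of words for its first $T''$ steps is then bounded independently of $h_2$ and $T'$. As $T'$ is large, there are at most $e^{O(\kappa)T'}$ words. If it is the very first leg of the past, it contributes a constant $C'$.

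By (B1), a word of length $n$ has at most $3n/q+3$ legs. The number of ways to choose their lengths, multiplied by the product of the factors $CC_3j$, is at most $C'(CC_3q)^{Cn/q}$. For large $q$ this is at most $C'e^{\kappa n}$. So there are at most $\delta^{-O(\kappa)}$ stopped words.

A stopped word $\omega$ has $w(\omega)<\delta/\tau$. Extend it by one of the $C'\delta^{-\alpha\gamma}$ words of Lemma \ref{count} with $\sigma=\delta^\gamma$. For two alive pasts with the same extended word, the difference $\Delta_{-n}$ lies in $\ker(\xi\circ A_\omega)$ and within $C'\delta^\gamma$ of the unstable line. Thus $|\Delta_{-n}|\le C'\delta^\gamma$, and the two values of $u$ differ by at most $C'\delta^{1+\gamma}$. \qed

\section{Removal of the kinks}\label{removal}

We now prove Proposition \ref{remove}.

\subsection{The scales}
Let $\delta$ tend to $0$, and put $N_1=\lfloor a_1\log(1/\delta)\rfloor$ and $N=\lfloor a_2\log(1/\delta)\rfloor$. Choose positive constants $a_1,\beta,a_2,\gamma$, in this order, so that $\beta<1/10$ and, for small $\delta$,
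\begin{gather*}
(K_0e^{C_2})^{N_1}\le\delta^{-1/2},\qquad e^{-\chi N_1/2}\le\delta^{3\beta},\\
K_0^{2N}\le\delta^{-\beta/2},\qquad N\le N_1/2,\qquad \gamma<\beta/10,\qquad \gamma\ll\eta a_2 .
\end{gather*}
These choices depend only on $G_0$ and (H). Finally, choose $\kappa\ll\eta$ so small that all the terms $O(\kappa)$ above and below are much smaller than $(1-\alpha)\gamma$. Let $G$, $W'$ and $S$ be given by Proposition \ref{porous}. For small $\delta$ we get:
\begin{equation}\label{gap}
\begin{gathered}
\text{for affine $u$ with bounded gradient, each interval of length $\delta$}\\
\text{contains an interval of length $\delta^{1+\gamma}$ disjoint from $u(S)$.}
\end{gathered}
\end{equation}

Put $\delta_1=\delta^{1-\beta}$. Apply \eqref{gap} at the scale $\delta_1$ to the coordinate functions. This divides $S$ into \emph{clusters} of diameter at most $C\delta_1$, at mutual distances at least $\delta_1^{1+\gamma}$. We keep only the clusters $Q$ that contain a point $z$ with $G^jz\in W'$ for $0\le j\le N_1$. Let $O_Q$ be the $\delta_1^{1+\gamma}/3$-neighborhood of $Q$.

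By Lemma \ref{slow}, the first $N_1-1$ iterates of the ball $B(Gz,\delta^{3/4})$, and the ball itself, stay at distance at least $c'\delta^{1/2}$ from the walls. So $G$ is affine on each of them. As $G$ is injective, the sets $G^j(O_Q)$ with $0\le j\le N_1$ are pairwise disjoint, for all $j$ and $Q$. Also, $O_Q$ meets a single hyperplane $\mathcal H$ of walls, so $G$ is affine on $\mathcal H\cap O_Q$.

\subsection{The perturbation}
Fix a cluster $Q$ and its point $z$. Let $\R e\oplus E^s$ be the splitting at $Gz$ of an admissible sequence which extends its itinerary up to time $N_1$. Let $s$ be the affine function with $s(Gz)=0$, $ds(e)=1$ and $ds|_{E^s}=0$. It parametrizes the line $Gz+\R e$.

In each interval $[3k\delta,(3k+1)\delta]$ with $|k\delta|\le C\delta_1$, property \eqref{gap} gives a gap of length $\delta^{1+\gamma}$ in $s(G(Q))$. In the next interval of length $\delta$, Lemma \ref{holes} gives a point $o_k$ of the line $Gz+\R e$. Define a piecewise affine increasing homeomorphism $h$ of $\R$ as follows. It fixes the centers of the gaps, and it is the identity beyond the extreme ones. It maps the interval between the middle halves of two consecutive gaps affinely onto the interval of radius $\delta^{1+\gamma}$ around the corresponding $s(o_k)$. It is affine on the remaining intervals. Then
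\[|h-\mathrm{id}|\le C\delta,\qquad |\log h'|\le\gamma\log(1/\delta)+C .\]

Between consecutive centers, let $h^{(j)}$ fix both centers and have derivative proportional to $(h')^{j/N}$. Put $h_j=h^{(j)}\circ(h^{(j-1)})^{-1}$. Then $h=h_N\circ\dots\circ h_1$, with $|h_j-\mathrm{id}|\le C\delta$ and $\Lip(h_j-\mathrm{id})\le C\gamma/a_2$.

Let $\psi$ be supported in $O_Q$ and equal to $1$ on the $\delta_1^{1+\gamma}/6$-neighborhood of $Q$, with $\Lip\psi\le C\delta_1^{-1-\gamma}$. For $1\le j\le N$ and $y\in G^j(O_Q)$, put $s_j=s(G^{1-j}y)$ and
\[G'(y)=G(y)+\psi(G^{-j}y)\,\big(h_j(s_j)-s_j\big)\,DG^j(Gz)\,e .\]
Do this for every cluster that we kept, and put $G'=G$ elsewhere. We call the sets $G^j(O_Q)$, $1\le j\le N$, the \emph{supports}.

By (H), $\|ds_j\|\,|DG^j(Gz)e|\le C$. Therefore
\[|G'-G|\le C\delta K_0^N\le\delta_1,\qquad \Lip(G'-G)\le C\gamma/a_2+CK_0^{2N}\delta\,\delta_1^{-1-\gamma}\le\eta/2 .\]
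By (S2), for small $\delta$ the class $\Lambda(G')$ lies in a fixed compact subset of the interior of $W'$.

\subsection{The class avoids the kinks}
Suppose that $(y_j)$ is an orbit in $\Lambda(G')$ with $y_0\in\Sigma_0$. We show that it leaves $V_1$, which is a contradiction.

\emph{The point $y_0$ is very close to $S$.} First, $y_{-j}$ lies in no support for $0\le j\le N_1/2$. Otherwise take the least such $j$. Then $y_0$ is within $CK_0^j\delta_1\ll\delta^{1/2}$ of some $G^i(O_Q)$ with $1\le i\le N_1$. But that set is $c'\delta^{1/2}$-away from the walls.

So $(y_j)_{j\le0}$ is a $\delta_1$-pseudo-orbit of $G$ with no jump in its last $N_1/2$ steps. Choose cells $X_j\ni y_j$. Their affine maps form a hyperbolic sequence, so they have an exact orbit $(x_j)$ which is $C\delta_1$-close to $(y_j)$. Sliding it along the unstable line, we place $x_0$ on a sheet through $y_0$. Then
\[|x_0-y_0|\le C\delta_1e^{-\chi N_1/2}\le C\delta^{1+2\beta}.\]
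For small $\delta$, the sequence $(x_j)$ is a past in $W'$, so $x_0\in S$. Its forward orbit follows that of $y_0$ for $N_1$ steps, so its cluster $Q$ was kept.

\emph{The orbit is pushed into a hole.} Since $2\beta>\gamma$, the number $s(y_1)$ avoids the middle halves of the gaps. Pulled back to time $0$, all the displacements during the next $N$ steps have size $O(\delta)$, so $\psi=1$ along the way. Hence
\[y_{N+1}=G^N(y'),\qquad y'=y_1+\big(h(s(y_1))-s(y_1)\big)e .\]
For one of the points $o=o_k$, the vector $y'-o$ is the sum of a multiple of $e$ of size at most $\delta^{1+\gamma}$ and a vector of $E^s$ of size at most $C\delta_1$.

Let $n$ and $D_j$ be given by Lemma \ref{holes} for $o$, and put $d_j=|y_{j+1}-G^jo|$. We have $n\ge N_1$, since the orbit of $o$ stays near $W'$ until then. The points $y_j$ with $N<j\le N_1$ lie in no support, and $G$ is affine along them. Thus
\[d_{N_1}\le C\delta^{1+\gamma}D_{N_1}+C\delta_1e^{-\chi N_1}\le C\delta^{1+\gamma}D_{N_1}.\]

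\emph{The orbit follows the hole.} For $j\ge N_1$ we have $D_j\ge ce^{\chi N_1}$. So each later perturbation has size at most $\delta_1\le\delta^{1+\gamma}D_j$. As long as $d_j<\min(r_0,\dist(G^jo,\Sigma_0))$, the difference evolves by matrices $\kappa$-close to $DG(G^jo)$, up to these perturbations. By (L3) and $n\le C\log(1/\delta)$, induction gives
\[d_j\le Cj\,e^{O(\kappa)j}\delta^{1+\gamma}D_j\le\delta^{1+\gamma-O(\kappa)}D_j\qquad(N_1\le j\le n).\]
By Lemma \ref{holes}, this is smaller than $\dist(G^jo,\Sigma_0)$ for $j<n$, and it is at most $\delta^{\gamma-O(\kappa)}$. So the induction continues up to time $n$, and $d_n$ tends to $0$ with $\delta$. Since $G^no\notin V_{3/2}$, we get $y_{n+1}\notin V_1$.

This proves Proposition \ref{remove}, and with it Theorem \ref{main}. \qed

\end{document}
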